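# Regression of log-concave distributions: a dimension-free linearization of the Wasserstein distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regression for univariate distributional responses rests on the quantile function, which places the Wasserstein space isometrically inside a Hilbert space. For multivariate distributions no such map exists, even up to a constant factor, and dimension-free substitutes have required Gaussian dependence or bounded condition numbers. We show that log-concavity is enough. Stochastic localization, driven by one shared Brownian motion, assigns to a distribution $\mu$ on $\mathbb R^d$ a random vector $Q_\mu$ with law $\mu$. We prove that the $L^2$ distance between $Q_\mu$ and $Q_\nu$ is at most 20 times the Wasserstein distance whenever one of $\mu,\nu$ is log-concave. The dimension is arbitrary, and the other distribution may be discrete. We also show that every log-concave distribution with bounded mean and covariance can be estimated to any fixed Wasserstein accuracy per coordinate from polynomially many observations in $d$. These results yield a regression method with a parametric Wasserstein rate, dimension-free constants, and a test with an explicit null distribution.

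## 1 Introduction

Distribution-valued responses arise whenever each subject contributes a sample of measurements. On the real line, the 2-Wasserstein distance is the $L^2$ distance between quantile functions. Fréchet regression then reduces to least squares followed by a projection (Petersen and Müller, 2019), and inference follows from Hilbert space limit theorems (Petersen et al., 2021).

This structure is lost in higher dimensions. The Wasserstein space over $\mathbb R^3$ has no bi-Lipschitz embedding into a Hilbert space, nor even a coarse one (Andoni et al., 2018). The general-purpose linearizations in use are only Hölder equivalent to the Wasserstein distance (Mérigot et al., 2020; Letrouit and Mérigot, 2026). For sliced distances the exponent deteriorates with the dimension (Niles-Weed and Shkrob, 2026; Zighem, 2026). For optimal maps from the uniform distribution on a convex body, the sharp exponent is $1/3$ (OpenAI, 2026; see also Letrouit and Manole, 2026).

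Constant-factor comparisons are available on restricted models. Gaussian distributions are the classical example (see Letrouit and Manole, 2026, and references there). Optimal maps also give such a comparison when a Brenier potential is both smooth and strongly convex, with a constant depending on its condition number (Manole et al., 2024). Park and Gaynanova (2026) prove a two-sided comparison for Gaussian copulas with regular marginals and build a regression theory on it. They leave open the extension to other dependence structures and the construction of tests with an explicit null distribution.

We remove the parametric assumption on dependence. Our model is the family of all log-concave distributions, the standard shape constraint of multivariate density estimation. It contains uniform distributions on convex bodies, Dirichlet and Wishart laws with suitable parameters, and degenerate Gaussians, and it is closed under affine maps. We impose no smoothness, no lower bound on densities, and no condition on eigenvalues.

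The linearization comes from stochastic localization (Eldan, 2013), which is a time change of the denoising diffusion used in generative modeling. Driving two such processes by one Brownian motion to bound the Wasserstein distance from above goes back to Eldan et al. (2020). The closest earlier work is by Alberts et al. (2025), who proposed the resulting metric as a Wasserstein surrogate and proved that it induces the same topology on distributions supported in a fixed compact set. Related maps have been studied for their regularity (Mikulincer and Shenfeld, 2024) and their stability in relative Fisher information (Chewi et al., 2025). To our knowledge, no constant-factor comparison on the log-concave family was known for this or any other Hilbertian metric.

There are three contributions.

1. **Equivalence with a universal constant** (Theorem 1). The localization metric lies between $d_W$ and $20\,d_W$ as soon as one of the two distributions is log-concave. Thus all log-concave distributions on $\mathbb R^d$ can be coupled simultaneously so that every pair is optimally coupled up to a factor of 20. The theorem extends to a class of multimodal distributions and to log-concave copulas.

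2. **Polynomial sample complexity** (Theorem 2). A log-concave distribution with covariance at most $I_d$ and mean of length at most $\sqrt d$ can be estimated with squared Wasserstein error $\varepsilon d$ from $(2d)^{C/\varepsilon^2}$ observations. The empirical measure needs exponentially many.

3. **Regression and testing** (Theorems 3 and 4). Least squares on the linearized responses converges uniformly at the rate $n^{-1/2}$ in Wasserstein distance, with constants free of $d$. Errors in the estimated responses pass through with no loss in rate. The global test statistic has a weighted chi-square limit.

Section 2 fixes notation. Section 3 introduces the metric and states its properties. Section 4 defines the regression method, Section 5 gives its convergence theory, and Section 6 discusses limitations. Proofs are in the supplementary material.

## 2 Preliminaries

**Notation.** We write $|x|$ for the Euclidean norm and $\|X\|=(\mathbb E|X|^2)^{1/2}$ for a random vector $X$. The letter $C$ denotes universal constants. Differential entropy, relative entropy and mutual information are denoted by $h$, $\mathrm{KL}$ and $I$. For a distribution $\mu$, let $\mu_t=\mu*\mathcal N(0,tI_d)$; the same symbol denotes its density. Let $\mathcal P_e$ be the set of distributions on $\mathbb R^d$ with $\int e^{\epsilon|x|}d\mu<\infty$ for some $\epsilon>0$. It contains every log-concave distribution and every empirical measure.

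**Background on optimal transport and entropy.** The Wasserstein distance $d_W(\mu,\nu)$ is the minimum of $\|X-Y\|$ over couplings of $\mu$ and $\nu$. Its square is jointly convex under mixtures, so $d_W(\mu_t,\nu_t)$ is nonincreasing in $t$. We use five standard facts about distributions with finite second moment.

- **(F1)** De Bruijn's identity: $\frac{d}{dt}h(\nu_t)=\frac12\int|\nabla\log\nu_t|^2d\nu_t$.
- **(F2)** Displacement convexity of entropy (Ambrosio et al., 2008, Chapter 10): if $T$ is the optimal map from $\nu_t$ to $\mu_t$, then
$$h(\mu_t)-h(\nu_t)\le\int\langle\nabla\log\nu_t(x),\,x-T(x)\rangle\,d\nu_t(x).$$
- **(F3)** Talagrand's (1996) inequality: $d_W^2(q,\mathcal N(0,uI_d))\le 2u\,\mathrm{KL}(q\,|\,\mathcal N(0,uI_d))$.
- **(F4)** If $O=v+\sqrt u\,G$ with $G$ standard Gaussian and independent of $v$, then $\|v-\mathbb E[v|O]\|^2\le 2u\,I(v;O)$. This follows from the I-MMSE formula of Guo et al. (2005) and the monotonicity of the mean squared error in the noise level.
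- **(F5)** Always $\nabla^2\log\mu_t\succeq -I_d/t$. If $\mu$ is log-concave, then $\nabla^2\log\mu_t\preceq0$, by Prékopa's theorem.

## 3 The localization metric and its properties

### 3.1 Diffusion quantiles

Fix a standard Brownian motion $B$ in $\mathbb R^d$, to be shared by all distributions. Let $\mathcal H$ be the Hilbert space of square-integrable $\mathbb R^d$-valued functions of $B$. For $\mu\in\mathcal P_e$, set
$$
a_\mu(\lambda,y)=\frac{\int x\,e^{\langle y,x\rangle-\lambda|x|^2/2}\,d\mu(x)}{\int e^{\langle y,x\rangle-\lambda|x|^2/2}\,d\mu(x)},
$$
and consider
$$
dy_\lambda=a_\mu(\lambda,y_\lambda)\,d\lambda+dB_\lambda,\qquad y_0=0. \tag{1}
$$
The following properties are well known (see El Alaoui and Montanari, 2022). A short proof is included for completeness.

**Lemma 1.** Equation (1) has a unique strong solution. The limit $Q_\mu=\lim_{\lambda\to\infty}y_\lambda/\lambda$ exists almost surely and has law $\mu$. The process $X^\mu_t=t\,y_{1/t}$ satisfies:

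(i) $X_t^\mu=Q_\mu+\xi_t$, where $\xi$ is a standard Brownian motion independent of $Q_\mu$;

(ii) up to null sets, $\sigma(X^\mu_u:u\ge t)$ equals $\mathcal F_t:=\sigma(B_\lambda:\lambda\le1/t)$.

Translating $\mu$ by $c$ translates $Q_\mu$ by $c$.

**Definition 1.** We call $Q_\mu\in\mathcal H$ the *diffusion quantile* of $\mu$. The *localization metric* is $d_{SL}(\mu,\nu)=\|Q_\mu-Q_\nu\|$.

Like a quantile function, $Q_\mu$ converts a fixed source of randomness into a sample from $\mu$. It needs no reference distribution or tuning parameter. For an empirical measure on $N$ points, the drift in (1) is a softmax average of the observations and costs $O(Nd)$ operations to evaluate.

### 3.2 Equivalence with the Wasserstein distance

To cover departures from log-concavity, let $\vartheta_\mu(t)$ be the smallest number in $[0,\infty]$ such that $\nabla^2\log\mu_t\preceq\vartheta_\mu(t)I_d$ everywhere, and put
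$$\Theta(\mu)=\int_0^\infty\vartheta_\mu(t)\,dt .$$
Log-concave distributions have $\Theta=0$ by (F5). If $\mu=\rho*\mathcal N(0,\tau I_d)$ with $\rho$ supported in a ball of radius $R$, then $\vartheta_\mu(t)\le R^2/(\tau+t)^2$, so $\Theta(\mu)\le R^2/\tau$ in every dimension.

**Theorem 1.** For every $d\ge1$ and all $\mu,\nu\in\mathcal P_e$,
$$
d_W(\mu,\nu)\;\le\; d_{SL}(\mu,\nu)\;\le\;20\,e^{4\Theta(\mu)}\,d_W(\mu,\nu).
$$
In particular, $d_W\le d_{SL}\le20\,d_W$ whenever at least one of the two distributions is log-concave.

The log-concave family therefore embeds into a Hilbert space with distortion at most 20, in every dimension. By the theorem of Andoni et al. (2018), the upper bound cannot hold without some restriction on the pair. Only one distribution is restricted here, so the other can be an empirical measure or any other estimator.

The difficulty lies in summing over noise levels. The usual estimate $\mathrm{KL}(\nu_t|\mu_t)\le d_W^2(\mu,\nu)/2t$ charges the full Wasserstein distance to every dyadic range of $t$, and these charges are not summable. Our proof charges each range only the *decrease* of $d_W^2(\mu_t,\nu_t)$ near that range, and these decreases telescope.

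There are two steps. First, an entropy identity and log-concavity bound the discrepancy between the two score processes by its correlation with the optimal displacement at the same noise level. Second, we bound that correlation by revealing the displacement through a Gaussian channel. Talagrand's inequality shows that whatever the channel reveals must be paid for by a decrease of $d_W^2(\mu_t,\nu_t)$.

Theorem 1 also extends the decoupled metric of Park and Gaynanova (2026) beyond Gaussian copulas. Write $\mu=T_\#\eta$ and $\nu=T'_\#\eta'$, where $\eta,\eta'$ have standard normal marginals and $T,T'$ act coordinatewise by nondecreasing functions. Every distribution has such a representation. With $\mu^{(j)}$ denoting the $j$th marginal, define
$$
d_{\rm cop}^2=\sum_{j=1}^d d_W^2(\mu^{(j)},\nu^{(j)})+d_{SL}^2(\eta,\eta').
$$

**Corollary 1.** Suppose that $\eta$ is log-concave, $T$ is bi-Lipschitz, and $\nu$ has finite second moment. Then
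$$
d_W(\mu,\nu)\le\{1+\mathrm{Lip}(T)\}\,d_{\rm cop},\qquad d_{\rm cop}\le\{1+40\,\mathrm{Lip}(T^{-1})\}\,d_W(\mu,\nu).
$$

### 3.3 Distribution estimation with polynomially many observations

Let $\mathcal L_d$ be the set of log-concave distributions on $\mathbb R^d$ with covariance at most $I_d$ and mean of length at most $\sqrt d$. Squared distances in this class are of order $d$, so the natural loss is $d_W^2/d$.

The empirical measure does poorly under this loss. By the Gaussian rate-distortion bound, every measure on $N$ points has loss at least $N^{-2/d}$ from $\mathcal N(0,I_d)$. Log-concave density estimation in Hellinger distance also has a rate exponent that deteriorates with $d$ (Kim and Samworth, 2016).

**Theorem 2.** For all $d\ge1$ and $N\ge2$, there is an $\mathcal L_d$-valued estimator $\hat\mu$, based on $N$ independent observations from $\mu$, such that
$$
\sup_{\mu\in\mathcal L_d}\ \frac1d\,\mathbb E\,d_W^2(\hat\mu,\mu)\le C\sqrt{\frac{\log(2d)}{\log N}} .
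$$

Consequently $(2d)^{C/\varepsilon^2}$ observations suffice for loss $\varepsilon$. The proof shows that every member of $\mathcal L_d$ is close to a low-degree polynomial image of a Gaussian vector. It uses a covariance bound of Guan (2024). Polynomial approximation was used in a related way by Bizeul and Klartag (2025) to learn Lipschitz functions under log-concave designs.

## 4 Regression with diffusion quantiles

Let $Z\in\mathbb R^p$ be a predictor with nonsingular covariance, and let $\omega\in\mathcal P_e$ be a random response. The global regression weight of Petersen and Müller (2019) is
$$s(Z,z)=1+(Z-\mathbb EZ)^\top\mathrm{Cov}(Z)^{-1}(z-\mathbb EZ).$$
Define
$$
M(z)=\mathbb E[s(Z,z)\,Q_\omega]\in\mathcal H,\qquad \omega_F(z)=\mathrm{Law}(M(z)).
$$
The expectation is over $(Z,\omega)$, and the law is taken over $B$.

The element $M(z)$ minimizes $\mathbb E[s(Z,z)\|Q_\omega-q\|^2]$ over $q\in\mathcal H$. When it is itself a diffusion quantile, $\omega_F(z)$ is the global Fréchet regression function for $d_{SL}$. In general, taking the law plays the role of the isotonic projection in the univariate method. This step is 1-Lipschitz from $\mathcal H$ to the Wasserstein space, so negative weights raise no question of existence or uniqueness.

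For estimation, let $(Z_i,\omega_i)$, $i=1,\dots,n$, be independent copies of $(Z,\omega)$. Let $\hat\omega_i\in\mathcal P_e$ be any estimates of the responses. With $s_n$ the weight computed from the sample mean $\bar Z$ and the sample covariance, set
$$
\hat M(z)=\frac1n\sum_{i=1}^n s_n(Z_i,z)\,Q_{\hat\omega_i},\qquad \hat\omega_F(z)=\mathrm{Law}(\hat M(z)).
$$
To sample from the fit, one solves (1) for each response along the same Brownian path and takes the weighted average of the results. To test for a predictor effect, we use
$$
F_n=\sum_{i=1}^n\|\hat M(Z_i)-\hat M(\bar Z)\|^2 .
$$

## 5 Convergence of the regression estimator

Write $\mathbf z=(1,\ \mathrm{Cov}(Z)^{-1/2}(z-\mathbb EZ))\in\mathbb R^{p+1}$, and define $\mathbf Z$ from $Z$ in the same way. All estimators are assumed to be measurable.

**Assumption 1.** Almost surely, $|\mathbf Z|\le K$ and $\Theta(\omega)\le\Theta_0$. The Wasserstein variance $\mathsf V=\inf_\rho\mathbb E\,d_W^2(\omega,\rho)$ is finite.

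Put $L=20e^{4\Theta_0}$, so that $L=20$ for log-concave responses. Let $r^2=n^{-1}\sum_i\mathbb E\,d_W^2(\hat\omega_i,\omega_i)$.

**Theorem 3.** Under Assumption 1, there is an event $A$ with $\mathbb P(A^c)\le(p+1)e^{-n/(8K^2)}$ such that
$$
\mathbb E\left[\mathbf 1_A\,\sup_{z\in\mathbb R^p}\frac{d_W^2(\hat\omega_F(z),\omega_F(z))}{|\mathbf z|^2}\right]\le L^2\left(\frac{8K^2\,\mathsf V}{n}+4r^2\right).
$$

The dimension enters only through $\mathsf V$ and $r$. No entropy, curvature or uniqueness condition is required, and any rate for the individual responses carries over to the fit. For responses in $\mathcal L_d$, each estimated from $N$ observations as in Theorem 2, the loss $d_W^2/d$ tends to zero in probability whenever $n\to\infty$ and $\log N/\log(2d)\to\infty$, with $K$ fixed.

**Theorem 4.** Fix the law of $(Z,\omega)$ and suppose that Assumption 1 holds. For each $n$, let the pairs $(\omega_i,\hat\omega_i)$ be independent and identically distributed, and independent of $Z_1,\dots,Z_n$. If $r\to0$, then
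$$
F_n\ \xrightarrow{\ d\ }\ \sum_{l\ge1}\lambda_l\,\chi^2_{p,l}.
$$
Here the $\chi^2_{p,l}$ are independent chi-square variables with $p$ degrees of freedom, and the $\lambda_l$ are the eigenvalues of the covariance operator of $Q_\omega$. They satisfy $\sum_l\lambda_l\le L^2\mathsf V$.

This is an analogue of the univariate test of Petersen et al. (2021) and the Gaussian test of Xu and Li (2025). It imposes no rate on $r$.

## 6 Discussion

Up to a universal constant, the Wasserstein geometry of log-concave distributions is that of a subset of a Hilbert space, and the linearizing map is explicit.

Several limitations remain.

- The constant 20 has not been optimized.
- As with other surrogate-based methods, $\omega_F$ is defined through the surrogate and generally differs from the Wasserstein Fréchet regression function. Its estimation error is controlled in $d_W$ itself.
- The estimator of Theorem 2 is not computationally efficient, and we do not claim that the exponent $\varepsilon^{-2}$ is sharp.
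- The first inequality of Corollary 1 needs Lipschitz marginal maps. For Gaussian copulas, Park and Gaynanova (2026) need only a Sobolev condition, which allows heavy tails.
- We have not studied the numerical discretization of (1) for empirical responses.

---

# Supplementary material

Section A proves the results of Section 3. Section B proves those of Section 5.

## A Proofs of results in Section 3

### A.1 Proof of Lemma 1

Let $X\sim\mu$, let $\tilde B$ be an independent Brownian motion, and put $y_\lambda=\lambda X+\tilde B_\lambda$. Bayes' formula gives $\mathbb E[X\,|\,y_r,\ r\le\lambda]=a_\mu(\lambda,y_\lambda)$. By the innovations theorem, $y_\lambda-\int_0^\lambda a_\mu(r,y_r)\,dr$ is a Brownian motion. Hence (1) has a weak solution.

The drift is smooth for $\lambda>0$. Because $\mu$ has an exponential moment, the drift is also uniformly Lipschitz in $y$ on $[0,1]\times\{|y|\le\epsilon\}$ for some $\epsilon>0$. Pathwise uniqueness follows by stopping. The Yamada–Watanabe theorem then gives a unique strong solution, with the same law as the process just constructed.

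That process satisfies $ty_{1/t}=X+t\tilde B_{1/t}$, and $t\tilde B_{1/t}$ is a Brownian motion. This proves the existence of $Q_\mu$ and (i). The solution is adapted to $B$, and $B$ is recovered from it through (1), which proves (ii). Finally, if $\mu$ is translated by $c$, then $y_\lambda+\lambda c$ solves the new equation. ∎

### A.2 Proof of Theorem 1

The lower bound holds because $(Q_\mu,Q_\nu)$ is a coupling. Both $d_W^2$ and $d_{SL}^2$ are the sum of the squared difference of the means and the corresponding quantity for the centered distributions. We may therefore assume that $\mu$ and $\nu$ are centered. We also assume $\Theta(\mu)<\infty$ and write $\vartheta=\vartheta_\mu$.

#### A.2.1 Notation and basic identities

Let $X_t=X^\nu_t=X_0+\xi^X_t$ and $Y_t=X^\mu_t=Y_0+\xi^Y_t$, where $X_0=Q_\nu$ and $Y_0=Q_\mu$. Put
$$
D_t=X_t-Y_t,\qquad U_t=\nabla\log\nu_t(X_t),\qquad V_t=\nabla\log\mu_t(Y_t),\qquad \sigma_t=U_t-V_t .
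$$
The σ-fields $\mathcal F_t$ decrease as $t$ increases. By Tweedie's formula and Lemma 1,
$$
U_t=\frac{a_\nu(1/t,X_t/t)-X_t}{t}=-\frac{\mathbb E[\xi_t^X\,|\,\mathcal F_t]}{t}. \tag{A.1}
$$
In particular, $\|U_t\|^2\le d/t$. For $u\ge t$, the vector $\xi^X_t/t-\xi^X_u/u$ is centered and independent of $\mathcal F_u$. Thus
$$
\mathbb E[U_t\,|\,\mathcal F_u]=U_u\qquad(u\ge t). \tag{A.2}
$$
The same statements hold for $V$, and (A.2) holds for $\sigma$.

Applying Itô's formula to $y_\lambda/\lambda$ gives
$$
X_t-X_u=\int_t^uU_s\,ds+\int_{1/u}^{1/t}\frac{dB_\lambda}{\lambda}. \tag{A.3}
$$
The same identity holds for $Y$, with $V$ in place of $U$ and the same stochastic integral.

By (1), $D_u$ is the average over $\lambda\in(0,1/u)$ of $\mathbb E[D_0|\mathcal F_{1/\lambda}]$. Blumenthal's zero-one law and $\mathbb ED_0=0$ show that $D_u\to0$ in $L^2$ as $u\to\infty$. Consequently,
$$
D_t=\int_t^\infty\sigma_u\,du,\qquad \|D_t\|^2=2\int_t^\infty(u-t)\|\sigma_u\|^2du. \tag{A.4}
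$$
The second identity uses $\mathbb E\langle\sigma_u,\sigma_{u'}\rangle=\|\sigma_{\max(u,u')}\|^2$. Both identities extend to $t=0$, since $D_t\to D_0$ in $L^2$. Define
$$
W=d_W(\mu,\nu),\qquad w(t)=d_W^2(\mu_t,\nu_t),\qquad \mathsf S^2=\int_0^\infty t\|\sigma_t\|^2dt=\tfrac12\|D_0\|^2<\infty .
$$

Finally, let $T_t$ be the optimal map from $\nu_t$ to $\mu_t$, and let
$$v_t=X_t-T_t(X_t).$$
Then $v_t$ is $\mathcal F_t$-measurable, $\|v_t\|^2=w(t)$, and $X_t-v_t\sim\mu_t$. We will need no regularity of $T_t$ in space or time.

#### A.2.2 An entropy inequality

The next lemma is the only place where the hypothesis on $\mu$ is used. Identity (A.5) is a form of the entropy representation of Föllmer (1985) and Lehec (2013).

**Lemma A.1.** For every $t>0$,
$$
\frac12\int_t^\infty\|\sigma_u\|^2du\le\mathbb E\langle v_t,\sigma_t\rangle+\vartheta(t)\big(\|D_t\|^2+W^2\big).
$$

*Proof.* We have $0\le h(\nu_u)-\frac d2\log(2\pi eu)\le\|X_0\|^2/2u$, and likewise for $\mu$. Hence $h(\mu_u)-h(\nu_u)\to0$ as $u\to\infty$.

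By (A.2), for $u\ge t$,
$$\|U_u\|^2-\|V_u\|^2=2\,\mathbb E\langle V_t,\sigma_u\rangle+\|\sigma_u\|^2 .$$
Integrating over $u$ and using (F1) and (A.4), we obtain
$$
h(\mu_t)-h(\nu_t)=\mathbb E\langle V_t,D_t\rangle+\frac12\int_t^\infty\|\sigma_u\|^2du. \tag{A.5}
$$
By (F2), the left side is at most $\mathbb E\langle U_t,v_t\rangle$.

The difference between $X_t-v_t$ and $Y_t$ is $D_t-v_t$, so the definition of $\vartheta$ gives
$$
\log\mu_t(X_t-v_t)\le\log\mu_t(Y_t)+\langle V_t,D_t-v_t\rangle+\tfrac12\vartheta(t)|D_t-v_t|^2 .
$$
Both $X_t-v_t$ and $Y_t$ have law $\mu_t$, so the logarithms cancel on taking expectations. Therefore
$$
\mathbb E\langle V_t,D_t\rangle\ge\mathbb E\langle V_t,v_t\rangle-\vartheta(t)\big(\|D_t\|^2+W^2\big).
$$
Substituting these two bounds into (A.5) proves the lemma. ∎

#### A.2.3 Revealing the optimal displacement

Fix $t>0$ and write $v=v_t$. Let $\xi'$ be a Brownian motion independent of $B$. For $u\ge2t$, define
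$$
O_u=v+\xi'_u,\qquad \mathcal G_u=\mathcal F_u\vee\sigma(O_s:s\ge u).
$$
The σ-fields $\mathcal G_u$ decrease in $u$. The increments of $\xi'$ after time $u$ are independent of $(B,\xi'_u)$. For functions of $B$, conditioning on $\mathcal G_u$ is therefore the same as conditioning on $(\mathcal F_u,O_u)$.

**Lemma A.2.** Let $u\ge2t$ and $\delta^2=w(t)-w(2u)$. Then
$$
\|v-\mathbb E[v|\mathcal G_u]\|\le\delta,\qquad
\|\mathbb E[\sigma_t|\mathcal G_u]\|\le\sqrt{\frac{8}{tu}}\;\delta+\frac1{u-t}\int_t^u\|\sigma_s\|\,ds .
$$

*Proof.* Let $J=I(v;O_u\,|\,\mathcal F_u)$.

*Step 1: the information is controlled by the decrease of $w$.* The increment $X_u-X_t$ is Gaussian and independent of $X_t$. Hence $X_u-v=T_t(X_t)+(X_u-X_t)$ has law $\mu_u$. It follows that
$$X_u-O_u\sim\mu_{2u},\qquad X_u-\xi'_u\sim\nu_{2u}.$$
Let $q$ be the conditional law of $O_u$ given $\mathcal F_u$. The vector $X_u$ is $\mathcal F_u$-measurable, so convexity of $d_W^2$ and (F3) yield
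$$
w(2u)\le\mathbb E\,d_W^2\big(q,\mathcal N(0,uI_d)\big)\le2u\,\mathbb E\,\mathrm{KL}\big(q\,|\,\mathcal N(0,uI_d)\big).
$$
The chain rule for relative entropy gives
$$
J+\mathbb E\,\mathrm{KL}\big(q\,|\,\mathcal N(0,uI_d)\big)=\mathbb E\,\mathrm{KL}\big(\mathcal N(v,uI_d)\,|\,\mathcal N(0,uI_d)\big)=\frac{w(t)}{2u}.
$$
Together these show that
$$
2uJ\le\delta^2. \tag{A.6}
$$
Applying (F4) conditionally on $\mathcal F_u$ proves the first assertion.

*Step 2: little information about $v$ means little information about $\sigma_t$.* Consider
$$
\zeta^X=\frac{\xi^X_t}{t}-\frac{\xi^X_u-\xi^X_t}{u-t}.
$$
This vector has law $\mathcal N(0,\tau I_d)$ with $\tau=1/t+1/(u-t)\le2/t$. It is independent of $X_0$, and it is uncorrelated with $\xi^X_s$ for every $s\ge u$. By Lemma 1(ii), it is independent of $\mathcal F_u$.

Any distribution with mean $m$ has relative entropy at least $|m|^2/2\tau$ with respect to $\mathcal N(0,\tau I_d)$. Apply this to the conditional law of $\zeta^X$ given $(\mathcal F_u,O_u)$. Then use the data processing inequality and (A.6):
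$$
\|\mathbb E[\zeta^X|\mathcal G_u]\|^2\le2\tau\,I(\zeta^X;O_u\,|\,\mathcal F_u)\le2\tau J\le\frac{2\delta^2}{tu}.
$$
Define $\zeta^Y$ from $\xi^Y$ in the same way. It satisfies the same bound, because $\mathcal F_u$ is also generated by $(Y_s)_{s\ge u}$.

By (A.1), $\mathbb E[\zeta^X|\mathcal F_t]=-U_t-(X_u-X_t)/(u-t)$, and similarly for $Y$. With (A.4), this gives
$$
\mathbb E[\zeta^Y-\zeta^X\,|\,\mathcal F_t]=\sigma_t-\frac1{u-t}\int_t^u\sigma_s\,ds .
$$
We have $\mathcal G_u\subset\mathcal F_t\vee\sigma(\xi')$, and $\xi'$ is independent of $B$. Conditioning the last identity on $\mathcal G_u$ and using the triangle inequality proves the second assertion. ∎

#### A.2.4 Summation over noise levels

We combine the two bounds of Lemma A.2 by chaining. Bounding a correlation by mutual information, and chaining such bounds, are ideas of Russo and Zou (2016) and Asadi et al. (2018).

**Lemma A.3.** We have
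$$\int_0^\infty|\mathbb E\langle v_t,\sigma_t\rangle|\,dt\le5W\mathsf S+24W^2 .$$

*Proof.* Write $\ell=\log2$ and $\delta_j(t)^2=w(t)-w(2^jt)$. Since $0\le w\le W^2$, for $0<a<b$ we have
$$
\int_a^b\delta_j(t)^2\,\frac{dt}t=\int_a^{2^ja}w(t)\,\frac{dt}t-\int_b^{2^jb}w(t)\,\frac{dt}t\le j\ell\,W^2 .
$$
Thus
$$
\int_0^\infty\delta_j(t)^2\,\frac{dt}t\le j\ell\,W^2. \tag{A.7}
$$

Fix $t$. For $k\ge1$, put $v^{(k)}=\mathbb E[v_t|\mathcal G_{2^kt}]$ and $\sigma^{(k)}=\mathbb E[\sigma_t|\mathcal G_{2^kt}]$. Lemma A.2 gives
$$
\|v_t-v^{(k)}\|\le\delta_{k+1}(t),\qquad
\|\sigma^{(k)}\|\le\frac{2^{(3-k)/2}}{t}\,\delta_{k+1}(t)+\frac1{2^k-1}\int_1^{2^k}\|\sigma_{\lambda t}\|\,d\lambda .
$$
Since $\|\sigma_s\|\le2\sqrt{d/s}$, we have $\|\sigma^{(k)}\|\to0$ as $k\to\infty$. Therefore $\mathbb E\langle v^{(k)},\sigma_t\rangle=\mathbb E\langle v_t,\sigma^{(k)}\rangle\to0$, and telescoping gives
$$
\mathbb E\langle v_t,\sigma_t\rangle=\mathbb E\langle v_t-v^{(1)},\sigma_t\rangle+\sum_{k\ge1}\mathbb E\langle v^{(k)}-v^{(k+1)},\sigma^{(k)}\rangle .
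$$
By orthogonality, $\|v^{(k)}-v^{(k+1)}\|\le\|v_t-v^{(k+1)}\|\le\delta_{k+2}(t)$. It follows that
$$
|\mathbb E\langle v_t,\sigma_t\rangle|\le\delta_2(t)\|\sigma_t\|
+\sum_{k\ge1}2^{(3-k)/2}\,\frac{\delta_{k+1}(t)\,\delta_{k+2}(t)}{t}
+\sum_{k\ge1}\frac{\delta_{k+2}(t)}{2^k-1}\int_1^{2^k}\|\sigma_{\lambda t}\|\,d\lambda .
$$

Now integrate in $t$. Use the Cauchy–Schwarz inequality, (A.7), and the scaling identity $\int_0^\infty t\|\sigma_{\lambda t}\|^2dt=\mathsf S^2/\lambda^2$. The three terms contribute at most
$$
\sqrt{2\ell}\;W\mathsf S,\qquad
2^{3/2}\ell\,W^2\sum_{k\ge1}\frac{\sqrt{(k+1)(k+2)}}{2^{k/2}},\qquad
\ell^{3/2}\,W\mathsf S\sum_{k\ge1}\frac{k\sqrt{k+2}}{2^k-1}.
$$
The first series is less than 12 and the second is less than 6. Since $\sqrt{2\ell}+6\ell^{3/2}<5$ and $12\cdot2^{3/2}\ell<24$, the lemma follows. ∎

#### A.2.5 Conclusion

Let $g(t)=\|D_t\|^2+W^2$, which is bounded by (A.4). Integrate Lemma A.1 over $t>0$ and apply Lemma A.3:
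$$
\tfrac12\mathsf S^2\le5W\mathsf S+24W^2+\int_0^\infty\vartheta(t)g(t)\,dt .
$$
Since $5W\mathsf S\le\frac14\mathsf S^2+25W^2$ and $\|D_0\|^2=2\mathsf S^2$, we obtain
$$
g(0)\le393\,W^2+8\int_0^\infty\vartheta(t)g(t)\,dt. \tag{A.8}
$$
If $\mu$ is log-concave, then $\vartheta=0$, and the proof is complete because $393<20^2$.

For the general case, note that the derivation of (A.8) used only properties (i) and (ii) of Lemma 1 and the identities (A.1), (A.2) and (A.4). All of these hold for the shifted processes $(X_{t_0+t},Y_{t_0+t})_{t\ge0}$, with σ-fields $\mathcal F_{t_0+t}$ and initial laws $\nu_{t_0},\mu_{t_0}$. As $w(t_0)\le W^2$, we get
$$
g(t_0)\le393\,W^2+8\int_{t_0}^\infty\vartheta(t)g(t)\,dt\qquad\text{for all }t_0\ge0 .
$$
Gronwall's inequality gives $g(0)\le393\,e^{8\Theta(\mu)}W^2$, which proves the theorem. ∎

### A.3 Proof of Corollary 1

We follow the triangle-inequality argument of Park and Gaynanova (2026). Let $w_0^2=\sum_jd_W^2(\mu^{(j)},\nu^{(j)})$. Projecting a coupling onto the coordinates shows that $w_0\le d_W(\mu,\nu)$.

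Applying $T$ and $T'$ to a single vector with law $\eta'$ couples each pair of marginals monotonically. Hence $d_W(T_\#\eta',\nu)\le w_0$, and so
$$
d_W(\mu,\nu)\le w_0+\mathrm{Lip}(T)\,d_W(\eta,\eta')\le w_0+\mathrm{Lip}(T)\,d_{SL}(\eta,\eta').
$$
This gives the first inequality.

Conversely,
$$d_W(\eta,\eta')\le\mathrm{Lip}(T^{-1})\,d_W(\mu,T_\#\eta')\le2\,\mathrm{Lip}(T^{-1})\,d_W(\mu,\nu).$$
Since $\eta'$ has Gaussian marginals, it belongs to $\mathcal P_e$. Theorem 1 now gives the second inequality. ∎

### A.4 Proof of Theorem 2

We use the following result of Guan (2024, Lemma 2.1); see also Klartag and Lehec (2025). Let $\mu$ be log-concave with mean zero and identity covariance, and let $A_\lambda=\mathrm{Cov}(Q_\mu\,|\,\mathcal F_{1/\lambda})$. Then
$$\mathbb E\,\mathrm{Tr}A_\lambda^2\le Cd\qquad\text{for all }\lambda>0.$$
The martingale $a_\lambda=a_\mu(\lambda,y_\lambda)$ satisfies $da_\lambda=A_\lambda\,dB_\lambda$. Consequently,
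$$
\|a_\lambda\|^2\le Cd\lambda. \tag{A.9}
$$

**Lemma A.4.** For every integer $m\ge1$, there are $\rho_1,\dots,\rho_M\in\mathcal L_d$ with $\log M\le(Cd)^{m^2+1}$ such that $\min_id_W^2(\mu,\rho_i)\le Cd/m$ for all $\mu\in\mathcal L_d$.

*Proof.* First let $\mu$ be log-concave with mean zero and identity covariance. Use the notation $Y_t,V_t$ of Section A.2. Put $b=1/m$ and $\hat Y_m=mB_{1/m}$. By (1) and (A.9),
$$\|Y_m-\hat Y_m\|^2\le Cd/m .$$

For $t=m,\ m-b,\ \dots,\ 2b$, define
$$
\hat Y_{t-b}=f_t(\hat Y_t)+G_t,\qquad f_t(x)=x+b\,\nabla\log\mu_t(x),\qquad G_t=\int_{1/t}^{1/(t-b)}\frac{dB_\lambda}{\lambda}.
$$
Each $f_t$ is 1-Lipschitz by (F5). The $G_t$ are independent $\mathcal N(0,bI_d)$ vectors, independent of $\hat Y_m$.

By (A.3), $Y_{t-b}=f_t(Y_t)+G_t+e_t$, where $e_t=\int_{t-b}^t(V_u-V_t)\,du$. By (A.2),
$$
\mathbb E[e_t|\mathcal F_t]=0,\qquad\|e_t\|^2\le b^2\big(\|V_{t-b}\|^2-\|V_t\|^2\big).
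$$
Hence $\|Y_{t-b}-\hat Y_{t-b}\|^2\le\|Y_t-\hat Y_t\|^2+\|e_t\|^2$. The error terms sum to at most $b^2\|V_b\|^2\le bd$. Since also $\|Y_b-Y_0\|^2=bd$, we conclude that
$$\|\hat Y_b-Y_0\|^2\le Cd/m .$$

The vector $\hat Y_b$ is a Lipschitz function $F$ of a standard Gaussian vector in $\mathbb R^{m^2d}$. It is $\sqrt m$-Lipschitz in the first block of $d$ variables and $\sqrt b$-Lipschitz in each of the other $m^2-1$ blocks. Its Jacobian therefore has squared Frobenius norm at most $2md$. Truncating the Hermite expansion of $F$ at degree $k=m^2$ incurs squared $L^2$ error at most $2md/k=2d/m$.

Every member of $\mathcal L_d$ is the image of such a $\mu$ under a 1-Lipschitz affine map. It is therefore within Wasserstein distance $C\sqrt{d/m}$ of the law of an $\mathbb R^d$-valued polynomial in $kd$ Gaussian variables, of degree at most $k$ and $L^2$ norm at most $C\sqrt d$.

These polynomials lie in a space of dimension
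$$d\binom{kd+k}{k}\le d\,\{e(d+1)\}^k .$$
The ball of radius $C\sqrt d$ in that space has a $\sqrt{d/m}$-net whose log-cardinality is at most $d\{e(d+1)\}^k\log(Cm)\le(Cd)^{k+1}$. Polynomials that are close in $L^2$ have laws that are close in $d_W$. For each net point whose law is within $C\sqrt{d/m}$ of $\mathcal L_d$, choose one member of $\mathcal L_d$ within that distance. These are the $\rho_i$. ∎

We select from this net by a minimum-distance rule in the spirit of Yatracos (1985). Kantorovich duality provides, for each pair $(i,j)$, functions $\phi_{ij},\psi_{ij}$ such that
$$
\phi_{ij}(x')+\psi_{ij}(y)\le|x'-y|^2,\qquad\int\phi_{ij}\,d\rho_i=d_W^2(\rho_i,\rho_j),\qquad\int\psi_{ij}\,d\rho_j=0 .
$$
Define $f_{ij}(x)=\sup_{x'}\{\phi_{ij}(x')-2|x-x'|^2\}$. Then, for all $x,x',y$,
$$\phi_{ij}(x')-2|x-x'|^2\le f_{ij}(x)\le2|x-y|^2-\psi_{ij}(y).$$
Integrating against optimal couplings shows that every $\mu$ with finite second moment satisfies
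$$
d_W^2(\rho_i,\rho_j)-2d_W^2(\mu,\rho_i)\le\int f_{ij}\,d\mu\le2d_W^2(\mu,\rho_j). \tag{A.10}
$$
Taking $\mu$ to be a point mass gives $|f_{ij}(x)|\le4|x|^2+8d$.

Let $\bar\mu$ be the empirical measure of the $N$ observations. Let $\hat\jmath$ minimize $\max_i\int f_{ij}\,d\bar\mu$ over $j$, and set $\hat\mu=\rho_{\hat\jmath}$. Put $\Delta=\max_{i,j}|\int f_{ij}\,d(\bar\mu-\mu)|$, and let $\rho_*$ be a net point nearest to $\mu$. By (A.10) and the definition of $\hat\jmath$,
$$
d_W^2(\rho_*,\hat\mu)-2d_W^2(\mu,\rho_*)-\Delta\;\le\;\max_i\int f_{i\hat\jmath}\,d\bar\mu\;\le\;2d_W^2(\mu,\rho_*)+\Delta .
$$
Therefore $d_W^2(\hat\mu,\mu)\le Cd/m+4\Delta$.

Borell's lemma gives $\int|x|^4d\mu\le Cd^2$ on $\mathcal L_d$. Symmetrization and the maximal inequality for Rademacher sums then yield $\mathbb E\Delta\le Cd\sqrt{\log(2M^2)/N}$. Thus
$$
\frac1d\,\mathbb E\,d_W^2(\hat\mu,\mu)\le\frac Cm+C\sqrt{\frac{(Cd)^{m^2+1}}{N}} .
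$$
Take $m=\lfloor c\sqrt{\log N/\log(2d)}\rfloor$, with $c$ a small universal constant. If $m\ge1$, then $(Cd)^{m^2+1}\le\sqrt N$, and the theorem follows. If $m=0$, any fixed member of $\mathcal L_d$ satisfies the claimed bound. ∎

## B Proofs of results in Section 5

Write $Q=Q_\omega$, $Q_i=Q_{\omega_i}$ and $\hat Q_i=Q_{\hat\omega_i}$. In this section, $\|\cdot\|$ is the norm of $\mathcal H$ and $\mathbb E$ averages over the data.

Theorem 1 gives $\|Q-Q_\rho\|\le L\,d_W(\omega,\rho)$ for every $\rho\in\mathcal P_e$, and $\mathcal P_e$ is dense in the Wasserstein space. Hence
$$
\mathbb E\|Q-\mathbb EQ\|^2\le L^2\mathsf V,\qquad\frac1n\sum_i\mathbb E\|\hat Q_i-Q_i\|^2\le L^2r^2. \tag{B.1}
$$

### B.1 Proof of Theorem 3

We have $s(Z,z)=\mathbf Z^\top\mathbf z$ and $\mathbb E\mathbf Z\mathbf Z^\top=I_{p+1}$. The residual $\varepsilon=Q-M(Z)$ therefore satisfies $\mathbb E[\varepsilon\mathbf Z^\top]=0$ and $\mathbb E\|\varepsilon\|^2\le L^2\mathsf V$.

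Let $\hat S=n^{-1}\sum_i\mathbf Z_i\mathbf Z_i^\top$ and $A=\{\hat S\succeq I_{p+1}/2\}$. The matrix Chernoff inequality (Tropp, 2012) gives the stated bound on $\mathbb P(A^c)$.

On $A$, we have $s_n(Z_i,z)=\mathbf Z_i^\top\hat S^{-1}\mathbf z$. Since $M$ is linear in $\mathbf z$,
$$
\hat M(z)-M(z)=\frac1n\sum_i\big(\varepsilon_i+\hat Q_i-Q_i\big)\,\mathbf Z_i^\top\hat S^{-1}\mathbf z .
$$
Also $n^{-1}\sum_i(\mathbf Z_i^\top\hat S^{-1}\mathbf z)^2=\mathbf z^\top\hat S^{-1}\mathbf z\le2|\mathbf z|^2$. The Cauchy–Schwarz inequality now gives, for all $z$,
$$
\frac{\|\hat M(z)-M(z)\|^2}{|\mathbf z|^2}\le8\,\Big\|\frac1n\sum_i\varepsilon_i\mathbf Z_i^\top\Big\|_{\mathcal H^{p+1}}^2+\frac4n\sum_i\|\hat Q_i-Q_i\|^2 .
$$
By independence, the first term has expectation at most $8K^2L^2\mathsf V/n$. By (B.1), the second has expectation at most $4L^2r^2$. Finally, $d_W(\hat\omega_F(z),\omega_F(z))\le\|\hat M(z)-M(z)\|$. ∎

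### B.2 Proof of Theorem 4

The sample covariance is invertible with probability tending to one, and we work on that event. Let $R_i=\widehat{\mathrm{Cov}}(Z)^{-1/2}(Z_i-\bar Z)$. Then $\sum_iR_i=0$ and $\sum_iR_iR_i^\top=nI_p$, so
$$
F_n=\Big\|n^{-1/2}\sum_i\hat Q_iR_i^\top\Big\|^2_{\mathcal H^p}.
$$

Given the predictors, the differences $\hat Q_i-Q_i$ are independent and identically distributed. Their common mean cancels because $\sum_iR_i=0$. By (B.1),
$$
\mathbb E\Big[\Big\|n^{-1/2}\sum_i(\hat Q_i-Q_i)R_i^\top\Big\|^2_{\mathcal H^p}\ \Big|\ Z_1,\dots,Z_n\Big]\le pL^2r^2\to0 .
$$

It remains to consider $n^{-1/2}\sum_i(Q_i-\mathbb EQ)R_i^\top$. By the central limit theorem in Hilbert space and Slutsky's lemma, it converges in distribution to $p$ independent centered Gaussian elements of $\mathcal H$, each with the covariance of $Q$. Expanding their squared norms in an eigenbasis gives the stated limit. The bound on $\sum_l\lambda_l$ is the first inequality in (B.1). ∎

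## References

Alberts, T., Xu, Y., and Ye, Q. (2025). Joint stochastic localization and applications. arXiv preprint.

Ambrosio, L., Gigli, N., and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser.

Andoni, A., Naor, A., and Neiman, O. (2018). Snowflake universality of Wasserstein spaces. *Ann. Sci. Éc. Norm. Supér.*, 51.

Asadi, A., Abbe, E., and Verdú, S. (2018). Chaining mutual information and tightening generalization bounds. *NeurIPS*.

Bizeul, P. and Klartag, B. (2025). Entropy and learning of Lipschitz functions under log-concave measures. arXiv preprint.

Chewi, S., Pooladian, A.-A., and Zhang, M. S. (2025). Stability of the Kim–Milman flow map. arXiv preprint.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. *IEEE Trans. Inf. Theory*, 68.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 23.

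Eldan, R., Mikulincer, D., and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.*, 48.

Föllmer, H. (1985). An entropy approach to the time reversal of diffusion processes. In *Stochastic Differential Systems*. Springer.

Guan, Q. (2024). A note on Bourgain's slicing problem. arXiv:2412.09075.

Guo, D., Shamai, S., and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory*, 51.

Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. *Ann. Statist.*, 44.

Klartag, B. and Lehec, J. (2025). Affirmative resolution of Bourgain's slicing problem using Guan's bound. *Geom. Funct. Anal.*, 35.

Lehec, J. (2013). Representation formula for the entropy and functional inequalities. *Ann. Inst. Henri Poincaré Probab. Stat.*, 49.

Letrouit, C. and Manole, T. (2026). Sharp stability of Brenier potentials and its link to Poincaré inequalities. arXiv:2610.37659.

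Letrouit, C. and Mérigot, Q. (2026). Embedding large subsets of Wasserstein spaces into Banach spaces. arXiv:2610.12029.

Manole, T., Balakrishnan, S., Niles-Weed, J., and Wasserman, L. (2024). Plugin estimation of smooth optimal transport maps. *Ann. Statist.*, 52.

Mérigot, Q., Delalande, A., and Chazal, F. (2020). Quantitative stability of optimal transport maps and linearization of the 2-Wasserstein space. *AISTATS*.

Mikulincer, D. and Shenfeld, Y. (2024). The Brownian transport map. *Probab. Theory Related Fields*, 190.

Niles-Weed, J. and Shkrob, J. (2026). Nearly sharp comparison results for sliced and max-sliced Wasserstein distances. arXiv:2608.13374.

OpenAI (2026). Sharp one-third stability of Brenier maps. Preprint, github.com/openai/math.

Park, J. and Gaynanova, I. (2026). Fréchet regression of multivariate distributions with nonparanormal transport. arXiv:2603.07014.

Petersen, A., Liu, X., and Divani, A. A. (2021). Wasserstein $F$-tests and confidence bands for the Fréchet regression of density response curves. *Ann. Statist.*, 49.

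Petersen, A. and Müller, H.-G. (2019). Fréchet regression for random objects with Euclidean predictors. *Ann. Statist.*, 47.

Russo, D. and Zou, J. (2016). Controlling bias in adaptive data analysis using information theory. *AISTATS*.

Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.*, 6.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 12.

Xu, H. and Li, H. (2025). Wasserstein $F$-tests for Fréchet regression on Bures–Wasserstein manifolds. *J. Mach. Learn. Res.*, 26.

Yatracos, Y. G. (1985). Rates of convergence of minimum distance estimators and Kolmogorov's entropy. *Ann. Statist.*, 13.

Zighem, A. (2026). Sharp comparisons of Wasserstein distances with their sliced variants. arXiv:2612.02888.
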